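\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\F}{\mathbb{F}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\CUT}{CUT}

\theoremstyle{definition}
\newtheorem{Def}{Definition}
\theoremstyle{remark}
\newtheorem{Rem}[Def]{Remark}
\newtheorem{Exa}[Def]{Example}
\theoremstyle{plain}
\newtheorem{Lem}[Def]{Lemma}
\newtheorem{Prop}[Def]{Proposition}
\newtheorem{Thm}[Def]{Theorem}
\newtheorem{Cor}[Def]{Corollary}

\title{Counting Support Sets in Hierarchical Models\\ and Facets of the Cut Polytope}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
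  We determine the growth of the number of support sets in the closure of the hierarchical model with all
  interactions of order at most $k$, for every fixed $k\ge 2$.  If the model has dimension $D$, then this number is
  $D^{(\frac{k+1}{2k}+o(1))D}$.  The same formula counts the facets of the marginal polytope, that is, the positive
  cocircuits of the oriented matroid of the model.  In particular, the $d$-dimensional cut polytope of a complete graph
  has $d^{(3/4+o(1))d}$ facets.  This solves a problem posed by Ziegler in 1999, with the optimal constant.  The result
  extends to the cut polytopes of all graphs of linear connectivity and to Bell polytopes.
\end{abstract}

\section{Introduction}

This paper is about hierarchical models, the exponential families that describe interactions of bounded order among
finitely many discrete random variables.  For such a model $\mathcal{E}$ we ask for the cardinality of
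\begin{equation}
  \{\supp(p) : p\in\overline{\mathcal{E}}\},
\end{equation}
where $\overline{\mathcal{E}}$ is the closure of $\mathcal{E}$ in the probability simplex.

The support sets record the ways in which a maximum likelihood estimate can fail to exist
\cite{BN78,EFRS06,WRM19}.  They correspond to the faces of the marginal polytope.  Building on \cite{GMS06}, J.~Rauh,
T.~Kahle and N.~Ay \cite{RKA11} characterized them by the signed circuits of an oriented matroid.  They also showed
that a monomial parametrization of the whole closure needs one parameter for each facet.  Support sets of small
cardinality are understood \cite{Kah10}, but these results do not say how many support sets or facets there are.

For binary variables with all pair interactions, which is the Ising model, the marginal polytope is the cut polytope
$\CUT(K_n)$, of dimension $d=\binom n2$.  Its facets have been studied extensively in combinatorial optimization and in
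the foundations of quantum mechanics \cite{DL97,Pit91}, and they have been enumerated for $n\le 8$ \cite{DD15}.  On the
basis of the small cases G.~M.~Ziegler \cite[Section~4.3]{Zie00} asked for a proof that there are more than $d^{cd}$
facets, for some $c>0$.  It is known that \emph{some} $0/1$-polytopes have that many facets.  I.~B\'ar\'any and A.~P\'or
\cite{BP01} proved this with random polytopes (see also \cite{GGM05}), and F.~Castillo and L.~Ferroni \cite{CF26}
recently constructed $d$-dimensional $0/1$-polytopes with $d^{(1-o(1))d}$ facets.  For the cut polytope itself we know of
no earlier lower bound that is superexponential in~$d$.

We prove that
\begin{equation}
  \label{eq:cut}
  \CUT(K_n)\ \text{ has }\ d^{(3/4+o(1))d} = n^{(3/4+o(1))n^2}\ \text{ facets.}
\end{equation}
This is a special case of Theorem~\ref{thm:main}, which treats interactions of any fixed order $k\ge2$ and variables
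with any fixed number of states.  The constant $3/4$ then becomes $(k+1)/2k$, both for the facets and for all support
sets.

The upper bound is a short volume computation.  The lower bound has two parts.  The first is a general method that turns
a family of minimization problems with different solutions into a family of different facets, at the price of a few
additional variables.  The second is a construction of such problems in which almost every parameter of the model stores
one of $n^{(k+1)/2-o(1)}$ values.  A factor $n$ comes from ordering the parameters, and a factor $n^{(k-1)/2}$ comes from
pencils of lines in a finite affine plane.

Section~\ref{sec:models} contains the main theorem and its proof.  After some preparation in Section~\ref{sec:facial} we
prove the upper bound in Section~\ref{sec:upper}, and the two parts of the lower bound in Sections~\ref{sec:tables}
and~\ref{sec:lower}.  Section~\ref{sec:relations} draws the consequences for cut polytopes, Bell polytopes and
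parametrizations of the closure.

\section{Hierarchical models}
\label{sec:models}

An integer $k\ge2$ is fixed throughout.  We write $[m]=\{1,\dots,m\}$, and $\mathbf 1[\,\cdot\,]$ is the indicator
function of a condition.  Logarithms are natural.

Consider finitely many variables $x_v$.  Each has a finite set of at least two states, and $\X$ is the product of these
sets.  Let $\Delta$ be a simplicial complex on the set of variables which contains all singletons and has no member with
more than $k$ elements.  We call the members of $\Delta$ \emph{interactions}, and we regard the sets of states as part of
the datum~$\Delta$.

\begin{Def}
  Let $\LL_\Delta\subseteq\mathbb{R}^{\X}$ be spanned by the functions that depend only on the variables of one
  interaction.  The \emph{hierarchical model} $\mathcal{E}_\Delta$ consists of the probability measures proportional to
  $\exp(f)$ with $f\in\LL_\Delta$.
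\end{Def}

Distinguish one state of each variable and call it $0$.  The products
\begin{equation}
  \label{eq:basis}
  \prod_{v\in A}\mathbf 1[x_v=s_v], \qquad A\in\Delta,\quad s_v\neq0 \text{ for all } v\in A,
\end{equation}
form a basis of $\LL_\Delta$.  The number $D$ of nonconstant products is the dimension of $\mathcal{E}_\Delta$.  Their
values at $x$ form a vector $a_x\in\{0,1\}^D$, and the \emph{marginal polytope} $P_\Delta=\conv\{a_x:x\in\X\}$ is a
full-dimensional $0/1$-polytope.  We identify $\LL_\Delta$ with the space of affine functions on~$P_\Delta$.

A subset of $\X$ is \emph{facial} if it is the zero set of a non-negative function in $\LL_\Delta$, that is, if it
indexes the vertices of a face of $P_\Delta$.  The support sets in $\overline{\mathcal{E}_\Delta}$ are exactly the
nonempty facial sets \cite[Section~2.1]{RKA11}.  Let $\sigma(\Delta)$ be their number, and let $\phi(\Delta)$ be the
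number of facets of $P_\Delta$.  Clearly $\phi(\Delta)\le\sigma(\Delta)$.

\begin{Def}
  A variable $v$ is \emph{universal} if $A\cup\{v\}\in\Delta$ for all $A\in\Delta$ with $|A|<k$.  To \emph{extend
    $\Delta$ by universal variables} means to add new variables and to take as interactions all sets of at most $k$
  variables whose old variables form a member of~$\Delta$.
\end{Def}

\begin{Thm}
  \label{thm:main}
  Fix $k,r\ge2$ and $\gamma>0$.  Let $\Delta$ range over a sequence of complexes on $n\to\infty$ variables with $r$
  states each.  Assume that $D\ge\gamma n^k$ and that at least $n^{1-o(1)}$ variables are universal.  Then both
  $\phi(\Delta)$ and $\sigma(\Delta)$ are of the form
  \begin{equation}
    \label{eq:main}
    n^{\left(\frac{k+1}{2}+o(1)\right)D} = D^{\left(\frac{k+1}{2k}+o(1)\right)D}.
  \end{equation}
\end{Thm}

The principal example is the \emph{$k$-interaction model}, in which every set of at most $k$ variables is an
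interaction.  Here all variables are universal, and $D=\sum_{i=1}^k\binom ni(r-1)^i$.

\subsection{Facial sets and auxiliary variables}
\label{sec:facial}

We begin with some standard ways of passing to a face.

\begin{Lem}
  \label{lem:facial}
  \leavevmode
  \begin{enumerate}
  \item If $\Y$ is facial and $f\in\LL_\Delta$ is non-negative on $\Y$, then $\{x\in\Y:f(x)=0\}$ is facial.
  \item Any system of conditions, each of which involves only the variables of one interaction, defines a facial set.
    The system may also contain equations $y=y'y''$ between universal variables with states $0$ and~$1$.
  \item If $\Y$ is facial, then the cone of non-negative functions in $\LL_\Delta|_{\Y}$ has at most $\phi(\Delta)$
    extreme rays.
  \item Deleting variables does not increase $\phi$.
  \item Let $\Delta'$ extend $\Delta$ by universal variables that have at most $N$ states in total, and let $\Delta''$
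    extend $\Delta$ by $N$ universal variables with $r$ states each.  Then $\phi(\Delta')\le\phi(\Delta'')$.
  \end{enumerate}
\end{Lem}
\begin{proof}
  For 1, add to $f$ a large multiple of a non-negative function with zero set $\Y$.  For 2, add up the indicator
  functions of the violations.  For an equation $y=y'y''$ use instead $y'y''-2y(y'+y'')+3y$, which is non-negative and
  vanishes exactly when the equation holds \cite{Ros75}.

  Every facet of a face of $P_\Delta$ is the intersection of this face with a facet of $P_\Delta$.  Hence no face has
  more facets than $P_\Delta$.  This gives 3, since the extreme rays correspond to the facets of the face indexed by
  $\Y$.  It also gives 4, by fixing the deleted variables at~$0$.

  For 5, encode a new variable of $\Delta'$ with $s$ states by $s-1$ new variables of $\Delta''$, using the zero vector
  for one state and the unit vectors for the others.  Fix the unused new variables at $0$.  The image of this encoding
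  is facial by 2.  The basis \eqref{eq:basis} shows that $\LL_{\Delta''}$ restricts to $\LL_{\Delta'}$ on the image.  So
  $P_{\Delta'}$ is affinely isomorphic to a face of $P_{\Delta''}$.
\end{proof}

By part 2 we can run a Boolean circuit of AND and NOT gates inside a face, using one binary universal variable for each
input and each gate.  This use of the cut polytope is known, see for example \cite{FMPT15}.

\subsection{The upper bound}
\label{sec:upper}

Bounding the number of facets of a $0/1$-polytope by a volume is an idea of B\'ar\'any, see \cite{FKR00,Zie00}.  We
combine it with the fact that a polytope with few vertices has small volume \cite{BF88,CP88}.

\begin{Prop}
  \label{prop:upper}
  A full-dimensional $0/1$-polytope $P\subseteq\mathbb{R}^D$ with $N\ge 2$ vertices has at most $(30\sqrt{D\log N})^D$
  nonempty faces.
\end{Prop}
\begin{proof}
  Triangulate $P$ without new vertices.  Every $D$-simplex has volume at least $1/D!$, and every face of $P$ has the
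  same affine hull as a face of one of these simplices.  So there are at most $2^{D+1}D!\vol(P)\le(4D)^D\vol(P)$ faces.

  Let $B$ be the Euclidean unit ball and $g$ a standard Gaussian vector in $\mathbb{R}^D$.  Urysohn's inequality
  \cite[Chapter~1]{Pis89} states that
  \begin{equation*}
    \left(\frac{\vol P}{\vol B}\right)^{1/D}\le\frac{\mathbb{E}\max_{a\in P}\langle g,a\rangle}{\mathbb{E}\|g\|}.
  \end{equation*}
  The maximum is that of $N$ centered Gaussian variables of variance at most $D$, so the numerator is at most
  $\sqrt{2D\log N}$.  Moreover $\mathbb{E}\|g\|\ge\sqrt{2D/\pi}$ and $(\vol B)^{1/D}\le\sqrt{2\pi\mathrm{e}/D}$.  Thus
  $(\vol P)^{1/D}\le\pi\sqrt{2\mathrm{e}\log(N)/D}$, and $4\pi\sqrt{2\mathrm{e}}<30$.
\end{proof}

In Theorem~\ref{thm:main} we have $N=r^n$ and $D=O(n^k)$.  Therefore
\begin{equation}
  \label{eq:upper}
  \log\sigma(\Delta)\le\tfrac{k+1}{2}\,D\log n+O(D).
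\end{equation}

\subsection{From minimizers to facets}
\label{sec:tables}

A polytope can have many faces and few facets.  When a non-negative function is decomposed into extreme ones, each
summand may vanish on a much larger set and retain almost nothing about the function.  We now show how a few additional
variables prevent this loss.

In this section the variables of $\Delta$ are $q_1,\dots,q_k$ and $x_1,\dots,x_N$.  The $q_i$ are universal and have the
states $1,\dots,Q$.  We call $q=(q_1,\dots,q_k)$ a \emph{query}.  Fix $\ell\ge1$ and a statistic
\begin{equation}
  \label{eq:statistic}
  c(x)=\sum_{b=1}^N c_b(x_b),\qquad c_b(x_b)\in\{0,1,\dots,2^\ell-1\},\quad c_b(0)=0.
\end{equation}

\begin{Def}
  The \emph{table} of $f\in\LL_\Delta$ is the function on $[Q]^k$ given by
  \begin{equation*}
    T_f(q)=\min\{c(x): x\text{ minimizes }f(q,\cdot)\}.
  \end{equation*}
\end{Def}

\begin{Prop}
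  \label{prop:tables}
  One can give each $q_i$ one more state, and extend $\Delta$ by universal variables with $O(Q+\sqrt N+\ell)$ states in
  total, such that the resulting complex $\Delta'$ satisfies
  \begin{equation*}
    \phi(\Delta')\ge|\{T_f:f\in\LL_\Delta\}|.
  \end{equation*}
  The implied constant depends only on~$k$.
\end{Prop}

The idea is to pose each query both with and without a perturbation of $f$ by $c$.  A fixed set of test states forces
every summand of the resulting function to be perturbed by a multiple of $c$ as well.  A summand for which this multiple
is nonzero determines the table.

\begin{proof}
  \emph{Step 1: The new variables.}  Give each $q_i$ the new state $0$, and extend the functions in $\LL_\Delta$ by
  treating this state like the state $1$.  Put $N'=\lceil\sqrt N\rceil$ and fix an injection $b\mapsto(b_1,b_2)$ from
  $[N]$ to $[N']^2$.  Add the universal variables
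  \begin{itemize}
  \item $s_i=(u_i,t_i)\in[Q]\times\{0,1\}$ for $1\le i<k$, and $s_k\in\{-(k-1),\dots,Q\}$,
  \item $v_1,v_2\in\{0,\dots,N'\}$,
  \item the bits $h_j,h'_j,h''_j\in\{0,1\}$ for $0\le j<\ell$.
  \end{itemize}
  Each pair $s_i$ counts as a single variable.  We consider two kinds of joint states.
  \begin{itemize}
  \item In a \emph{working state} we have $s_k>0$, $q=(u_1,\dots,u_{k-1},s_k)$ and $v_1=v_2=0$, and all new bits vanish.
  \item In a \emph{test state} we have $s_k\le0$, $q=0$ and $v_1,v_2>0$, and $x_b=0$ unless $(b_1,b_2)=(v_1,v_2)$.
  \end{itemize}
  The set $\Y$ of all working and test states is facial by Lemma~\ref{lem:facial}, because it is defined by the
  following conditions on pairs of variables: $q_i\in\{0,u_i\}$ for $i<k$; $q_k\in\{0,s_k\}$; $q_i=0$ if and only if
  $s_k\le0$; $v_i=0$ if and only if $s_k>0$; each new bit vanishes if $s_k>0$; and $v_i\in\{0,b_i\}$ if $x_b\ne0$.

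  \emph{Step 2: A non-negative function for each table.}  Define
  \begin{equation*}
    \eta=\sum_{j=0}^{\ell-1}2^j(h_j-h'_j-h''_j),\qquad
    \delta=\prod_{j<k}t_j-\sum_{i=1}^{k-1}\mathbf 1[s_k=-i]\prod_{j<k,\,j\ne i}t_j .
  \end{equation*}
  If $s_k\ge0$, then $\delta=t_1\cdots t_{k-1}\in\{0,1\}$.  For $f\in\LL_\Delta$ define a function on $\Y$ by
  \begin{equation}
    \label{eq:F}
    F_f=
    \begin{cases}
      M\bigl(f(q,x)-\min f(q,\cdot)\bigr)+2\delta\,\bigl(c(x)-T_f(q)\bigr) & \text{in working states,}\\
      (c(x)+\eta+\delta)(c(x)+\eta+\delta-1) & \text{in test states.}
    \end{cases}
  \end{equation}
  We choose $M$ so large that $F_f\ge0$.  This is possible because $c(x)\ge T_f(q)$ for every minimizer $x$, and because
  a product of two consecutive integers is non-negative.

  We check that $F_f\in\LL_{\Delta'}|_{\Y}$.  In a test state $q=0$ and at most one $x_b$ is nonzero.  So on test states
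  $c^2=\sum_b c_b^2$, and $f$ agrees with a function $f_1$ that is a sum of functions of single variables $x_b$.  Hence
  on $\Y$
  \begin{equation*}
    F_f=Mf+2\delta(c+\eta)+2c\eta+\eta^2-\eta
    +\mathbf 1[s_k\le0]\Bigl(\sum_b(c_b^2-c_b)-Mf_1\Bigr)+\psi .
  \end{equation*}
  Here $\psi=\delta^2-\delta$ if $s_k\le0$, and $\psi=-M\min f(q,\cdot)-2\delta T_f(q)$ with
  $q=(u_1,\dots,u_{k-1},s_k)$ if $s_k>0$.  The function $\psi$ depends only on $s_1,\dots,s_k$.  Each summand of $\delta$
  depends on $k-1$ universal variables.  Thus all terms lie in $\LL_{\Delta'}$.

  \emph{Step 3: What the test states enforce.}  Let $Z$ be the set of test states with $c+\eta+\delta\in\{0,1\}$.  It
  does not depend on $f$.  Let $G\in\LL_{\Delta'}$ vanish on $Z$.  For $u\in[Q]^{k-1}$ let $\partial_uG$ arise from $G$ by
  taking, for each $i<k$, the difference between the values at $s_i=(u_i,1)$ and $s_i=(u_i,0)$.  This annihilates every
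  summand of $G$ that does not involve all of $s_1,\dots,s_{k-1}$.  So $\partial_uG$ is a sum of functions of one variable
  each, and we may write
  \begin{equation*}
    \partial_uG=\alpha_0(s_k,q,v)+\sum_b\alpha_b(x_b)+\sum_j(\beta_jh_j+\beta'_jh'_j+\beta''_jh''_j),\qquad\alpha_b(0)=0 .
  \end{equation*}
  A test state with $s_k=0$ and $c+\eta=0$ lies in $Z$ for all values of $t_1,\dots,t_{k-1}$.  Hence $\partial_uG$ vanishes
  there.  We compare such states with the one that has the same $v$ and in which $x$ and all new bits vanish.  Setting
  two or three bits to $1$ gives
  \begin{equation*}
    \beta_j+\beta'_j=0,\qquad\beta_j+\beta''_j=0,\qquad\beta_{j+1}+\beta'_j+\beta''_j=0 .
  \end{equation*}
  So $\beta'_j=-2^j\rho_u$, where $\rho_u:=\beta_0$.  Next take $v=(b_1,b_2)$, give $x_b$ any state, and let the $h'_j$ be
  the binary digits of $c_b(x_b)$.  This gives
  \begin{equation}
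    \label{eq:pinned}
    \alpha_b=\rho_u\,c_b\qquad\text{for all } b\in[N].
  \end{equation}

  We claim that $\rho_u$ does not depend on $u$.  Fix $i<k$ and all $u_j$ with $j\neq i$.  Apply to $G$ the above
  differences in the variables $s_j$ with $j<k$, $j\ne i$, and also the difference between $h_0=1$ and $h_0=0$.  These are
  again differences in $k-1$ variables, so the result is a sum of functions of one variable each.  Set $q=0$, $x=0$,
  $v=(1,1)$, and set the other new bits to zero.  What remains has the form $\chi(s_i)+\chi'(s_k)$, and
  \begin{equation*}
    \rho_u=\chi(u_i,1)-\chi(u_i,0).
  \end{equation*}
  If $(t_i,s_k)=(0,0)$ or $(t_i,s_k)=(1,-i)$, then $\delta=0$ for all values of the other $t_j$, while
  $c+\eta=h_0\in\{0,1\}$.  In these two cases all states involved lie in $Z$.  Therefore $\chi(u_i,0)=-\chi'(0)$ and
  $\chi(u_i,1)=-\chi'(-i)$, so $\rho_u$ does not depend on $u_i$.  As $i$ was arbitrary, the claim follows.

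  Write $\rho(G)$ for the common value of the $\rho_u$.  It is a fixed signed sum of values of $G$ at test states, and
  hence a linear function of $G|_{\Y}$.  For $s_k=0$ we have $(h_0+\delta)(h_0+\delta-1)=2h_0t_1\cdots t_{k-1}$, so
  $\rho(F_f)=2$.

  \emph{Step 4: Choosing a facet.}  Write $F_f$ as a sum of generators of extreme rays of the cone of non-negative
  functions in $\LL_{\Delta'}|_{\Y}$.  Each summand vanishes wherever $F_f$ does, in particular on $Z$.  Since
  $\rho(F_f)=2$, some summand $G_f$ has $\rho(G_f)\ne0$.

  Suppose that $G_f$ and $G_{f'}$ span the same ray, and extend $G_f$ to $G\in\LL_{\Delta'}$.  Fix a query $q=(u,s_k)$.
  Let $x$ minimize $f(q,\cdot)$ with $c(x)=T_f(q)$, and choose $x'$ in the same way for $f'$.  By \eqref{eq:F}, $G$
  vanishes on the working states given by $(q,x)$ and by $(q,x')$, for all $t_1,\dots,t_{k-1}$.  So $\partial_uG$
  vanishes at two points that differ only in $x$.  Now \eqref{eq:pinned} yields $\rho(G)(c(x)-c(x'))=0$, that is,
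  $T_f(q)=T_{f'}(q)$.  Thus different tables lead to different extreme rays, and part~3 of Lemma~\ref{lem:facial}
  finishes the proof.
\end{proof}

\begin{Exa}
  \label{exa:perm}
  Let $k=2$ and $Q=N$, let the $x_b$ be binary, and put $c(x)=\sum_b b\,x_b$.  For permutations $\pi_1,\dots,\pi_N$ of
  $[N]$ consider
  \begin{equation*}
    f(q,x)=\sum_{b=1}^N\bigl(2\pi_{q_1}(b)-2q_2-1\bigr)x_b .
  \end{equation*}
  The only minimizer is the indicator vector of $\{b:\pi_{q_1}(b)\le q_2\}$.  So $T_f$ determines all the permutations,
  and there are at least $(N!)^N$ tables.  By Proposition~\ref{prop:tables} and Lemma~\ref{lem:facial}, the binary
  $2$-interaction model on $O(N)$ variables has at least $(N!)^N$ facets.  This already answers Ziegler's question, with
  a small constant.  Permutations are also behind the polytopes of \cite{CF26}, whose construction draws on
  hypersimplices and permutohedra.
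\end{Exa}

\subsection{The lower bound}
\label{sec:lower}

In Example~\ref{exa:perm} a query reveals the positions of the $j$ smallest entries in a row of parameters.  To reach
\eqref{eq:upper} it must also measure their sum.  For this we multiply the row by an integer $\kappa$ which is itself
part of the minimization, so that the optimal $\kappa$ reveals the sum.  We then need about $D$ measurements, but we can
afford only $o(D)$ queries.  So each query has to examine many rows that do not disturb one another.

The next lemma provides such sets of rows.  It is a weak hypergraph version of the theorem of N.~Alon, A.~Moitra and
B.~Sudakov \cite{AMS13} on nearly complete graphs that are unions of large induced matchings.  The idea of exchanging
letters between words is taken from their paper.  A \emph{matching} is a set of disjoint edges, possibly empty.  It is
\emph{induced} if the union of its edges contains no further edge.

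\begin{Lem}
  \label{lem:matchings}
  Fix $k,r\ge2$.  Let $W=[4k]^t$, $R=|W|$ and $\B=W\times[r-1]$.  There is $\beta>0$ such that for all large $t$ there
  are a $k$-uniform hypergraph $\HH$ on $\B$ and an integer $J\le R^{1-\beta}$ with the following properties.
  \begin{enumerate}
  \item As $t\to\infty$, all but $o(|\B|^k)$ of the tuples in $\B^k$ list the elements of an edge.
  \item $\HH$ is a union of induced matchings $\M_\mu$, $\mu\in[J]^k$.
  \item The elements of $\B$ covered by one $\M_\mu$ have distinct first components.
  \end{enumerate}
\end{Lem}
\begin{proof}
  Call two words in $W$ \emph{close} if they agree in at least $t/(2k)$ positions.  Put
  $g=\lfloor\exp(t/(20k^2))\rfloor$ and consider the following experiment.  Choose $k$ independent uniform words.  Make
  $g$ copies of this tuple.  In each copy and at each position permute the $k$ letters among the $k$ words, uniformly and
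  independently.  Finally attach an independent uniform element of $[r-1]$ to each word.  This produces $g$ tuples, each
  of which is uniformly distributed in $\B^k$.

  Different positions are independent.  Two words of the same tuple agree at a given position with probability
  $1/(4k)$.  For two words of different tuples this probability lies between $1/k$ and $5/(4k)\le5/8$.  Call the outcome
  \emph{good} if the $gk$ words are distinct, and two of them are close exactly when they belong to different tuples.
  By Hoeffding's inequality the outcome fails to be good with probability at most
  \begin{equation*}
    (gk)^2\bigl(\exp(-t/(8k^2))+(5/8)^t\bigr)=o(1).
  \end{equation*}

  For $\tau\in\B^k$ let $P(\tau)$ be the probability that the outcome is good and contains $\tau$.  Then
  $P(\tau)\le g/|\B|^k$ and $\sum_\tau P(\tau)=(1-o(1))g$.  So $P(\tau)\ge g/(2|\B|^k)$ for all but $o(|\B|^k)$ tuples.
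  Put $J=\lceil Rg^{-1/(2k)}\rceil$, which is at most $R^{1-\beta}$ for a suitable $\beta>0$, and repeat the experiment
  $J^k$ times independently.  Since $J^kg/|\B|^k\to\infty$, there is a realization in which all but $o(|\B|^k)$ tuples
  occur in a good outcome.

  Let $\M_\mu$ consist of the tuples of the $\mu$th outcome, regarded as sets, if this outcome is good, and let it be
  empty otherwise.  Let $\HH$ be the union of the $\M_\mu$.  No edge of $\HH$ contains two close words, so each $\M_\mu$
  is induced.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  Since $\log D=k\log n+O(1)$, the two expressions in \eqref{eq:main} agree.  In view of \eqref{eq:upper} it remains to
  bound $\phi(\Delta)$ from below.

  \emph{Step 1: Blocks and rows.}  Choose $\omega\to\infty$ with $\omega=n^{o(1)}$ such that there are at least
  $n/\omega$ universal variables, and set aside $\lceil n/\omega\rceil$ of them.  Apply Lemma~\ref{lem:matchings} with the
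  least $t$ for which $R^\beta\ge\omega^2$.  Then $R=n^{o(1)}$ and $J\le R/\omega^2$.  Let $p$ be the largest prime with
  $Rp^2\le n-\lceil n/\omega\rceil$, and put $m=p^2$.  By the prime number theorem $Rm=(1-o(1))n$.  In particular
  $m=n^{1-o(1)}$.

  Pick $Rm$ variables that were not set aside, index them by $W\times\F_p^2$, and call them the \emph{main variables}.
  Let $\Delta_0$ be the restriction of $\Delta$ to them.  By parts~4 and~5 of Lemma~\ref{lem:facial}, we have
  $\phi(\Delta)\ge\phi(\Delta')$ for every extension $\Delta'$ of $\Delta_0$ by universal variables with at most
  $n/\omega$ states in total.

  The elements of $\B$ are called \emph{blocks}.  For a block $I=(w,s)$ and a point $b\in\F_p^2$ let $x_{I,b}$ be the
  indicator that the main variable $(w,b)$ is in state $s$.  We number the blocks by $0,\dots,|\B|-1$ and the points by
  $1,\dots,m$.  Edges of $\HH$ are written as $E=\{I_1<\dots<I_k\}$.

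  A \emph{row} is a pair $(E,a)$ with $E\in\HH$ and $a=(a_1,\dots,a_{k-1})\in(\F_p^2)^{k-1}$.  Let $S(E,a)$ be the set of
  points $b$ for which the main variables in the product $x_{I_1,a_1}\cdots x_{I_{k-1},a_{k-1}}x_{I_k,b}$ form an
  interaction, and let $\nu(E,a)=|S(E,a)|$.  These products are distinct basis functions \eqref{eq:basis}.  Every other
  basis function has fewer than $k$ factors, or involves a variable that is not main, or has blocks that do not form an
  edge.  There are $o(n^k)$ functions of each kind, so
  \begin{equation}
    \label{eq:rows}
    \sum_{(E,a)}\nu(E,a)=(1-o(1))D .
  \end{equation}

  \emph{Step 2: A circuit.}  Let $K<p$ be a positive integer, to be fixed in a moment, and put $\Lambda=2K^{k-1}+1$.  We
  describe a Boolean circuit.  Its input consists of the binary digits of
  \begin{equation*}
    \mu\in[J]^k,\qquad a\in(\F_p^2)^{k-1},\qquad j\in[m],\qquad (\kappa_I)_{I\in\B}\in[K]^{\B}.
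  \end{equation*}
  For $E\in\M_\mu$ we call $I_1,\dots,I_{k-1}$ the \emph{factor blocks} and $I_k$ the \emph{free block} of $E$, and we
  put $\kappa_E=\kappa_{I_1}\cdots\kappa_{I_{k-1}}$.  Blocks not covered by $\M_\mu$ are \emph{idle}.  In the factor block
  $I_i$ we \emph{select} the $\kappa_{I_i}+1$ lines of the plane $\F_p^2$ that pass through $a_i$ and have the slopes
  $0,\dots,\kappa_{I_i}$.  No lines are selected in free or idle blocks.  The circuit computes:
  \begin{itemize}
  \item a bit saying whether the input lies in the stated ranges;
  \item for each block $I$ and each of the $(K+1)p$ lines $L$ with slope in $\{0,\dots,K\}$, the indicator $z_{I,L}$ that
    $L$ is selected in $I$;
  \item for each block $I$ the indicator $y_I$ that $I$ is free;
  \item the binary digits of the integers
    \begin{gather*}
      \lambda_I=
      \begin{cases}
        \Lambda(2m+1-2j)\kappa_E&\text{if $I$ is the free block of $E\in\M_\mu$,}\\
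        0&\text{if $I$ is not free,}
      \end{cases}\\
      \Gamma=\sum_{E\in\M_\mu}\bigl(\Lambda j^2\kappa_E+\kappa_E^2\bigr),\qquad
      U=\sum_{I\text{ factor block}}\bigl((p-1)(\kappa_I+1)+1\bigr).
    \end{gather*}
  \end{itemize}
  The number $U$ counts the pairs $(I,b)$ such that $b$ lies on a line selected in~$I$.

  Each output is obtained by looking up $\M_\mu$ in a list of size $R^{O(1)}$ and performing $R^{O(1)}$ arithmetic
  operations on integers with $O(\log n)$ digits.  So the circuit needs at most $Kp\,(R\log n)^C$ inputs and gates, where
  $C$ depends only on $k$ and $r$.  We fix
  \begin{equation*}
    K=\bigl\lfloor p\,\omega^{-2}(R\log n)^{-C}\bigr\rfloor=n^{1/2-o(1)} .
  \end{equation*}
  Then there are at most $n/\omega^2$ inputs and gates.

  Extend $\Delta_0$ by one binary universal variable for each input and each gate, and by $k$ universal query variables
  $q_1,\dots,q_k$ with $Q=Jm\le n/\omega^2$ states each.  Call the result $\Delta_1$.  We identify the states of $q_i$
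  with the pairs $(\mu_i,a_i)$ for $i<k$, and the states of $q_k$ with the pairs $(\mu_k,j)$.  The numbers $\lambda_I$,
  $\Gamma$ and $U$ are now regarded as linear functions of the variables that hold their digits.

  \emph{Step 3: Admissible states.}  Call a joint state \emph{admissible} if
  \begin{enumerate}
  \item[(i)] the input lies in the stated ranges and agrees with the query, and all gates have their correct values;
  \item[(ii)] for every block $I$ that is not free, $x_{I,b}=1$ exactly if $b$ lies on a line selected in~$I$.
  \end{enumerate}
  The admissible states form a facial set.  Indeed, (i) together with the conditions $z_{I,L}\le x_{I,b}$ for $b\in L$
  defines a facial set, by part~2 of Lemma~\ref{lem:facial}.  On this set the function
  $\sum_{I}(1-y_I)\sum_bx_{I,b}-U\in\LL_{\Delta_1}$ is non-negative, and it vanishes exactly when (ii) holds.  So part~1
  of that lemma applies.

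  By part~3 of Lemma~\ref{lem:matchings}, different blocks covered by $\M_\mu$ refer to different main variables.  Hence,
  for a given query, the admissible states are obtained by choosing the numbers $\kappa_I\in[K]$ and the vectors
  $(x_{I,b})_b\in\{0,1\}^m$ of the free blocks, arbitrarily and independently.

  Consider the functions
  \begin{equation*}
    \xi_{I,b}=\sum_{L\ni b}z_{I,L}-x_{I,b}.
  \end{equation*}
  Two lines through $a_i$ have no other common point.  Therefore every admissible state satisfies
  \begin{equation}
    \label{eq:xi}
    \begin{aligned}
      \xi_{I_i,b}&=\kappa_{I_i}\mathbf 1[b=a_i] &&\text{for the factor blocks $I_i$ of each } E\in\M_\mu,\\
      \xi_{I,b}&=x_{I,b}=0&&\text{for the idle blocks } I .
    \end{aligned}
  \end{equation}

  \emph{Step 4: The functions to be minimized.}  Let $\mathcal{K}$ be the set of products of $k-1$ numbers from $[K]$.
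  Counting only products of primes shows that $|\mathcal{K}|=K^{k-1-o(1)}=n^{(k-1)/2-o(1)}$.  For each row $(E,a)$, with
  $\nu=\nu(E,a)$, choose
  \begin{equation}
    \label{eq:data}
    \text{a bijection }\pi\colon S(E,a)\to[\nu]\qquad\text{and}\qquad\theta_1,\dots,\theta_\nu\in\mathcal{K}.
  \end{equation}
  The choices for different rows are independent, and we suppress the row in the notation for $\pi$ and $\theta$.  With
  $\theta_0=0$ put
  \begin{equation*}
    w_{E,a,b}=2\Lambda(\pi(b)-m-1)-2(\theta_{\pi(b)}-\theta_{\pi(b)-1})\qquad\text{for } b\in S(E,a),
  \end{equation*}
  and put $w_{E,a,b}=0$ for the other points $b$.  Define
  \begin{equation}
    \label{eq:f0}
    f_0=\sum_{(E,a')}\sum_b w_{E,a',b}\;\xi_{I_1,a'_1}\cdots\xi_{I_{k-1},a'_{k-1}}\,x_{I_k,b}
    +\sum_I\lambda_I\sum_bx_{I,b}+\Gamma .
  \end{equation}
  After expanding, each monomial with a nonzero coefficient involves at most $k$ variables, and its main variables form
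  an interaction.  So $f_0\in\LL_{\Delta_1}$.  Let $f$ be $f_0$ plus a large multiple of a non-negative function in
  $\LL_{\Delta_1}$ that vanishes exactly on the admissible states.  Every query has admissible states.  Thus the
  minimizers of $f(q,\cdot)$ are the minimizers of $f_0$ among the admissible states with query~$q$.

  Fix a query $(\mu,a,j)$ and restrict $f_0$ to the admissible states.  Since $\M_\mu$ is induced, every edge outside
  $\M_\mu$ contains an idle block.  By \eqref{eq:xi}, only the rows $(E,a)$ with $E\in\M_\mu$ contribute to
  \eqref{eq:f0}, and
  \begin{equation}
    \label{eq:split}
    f_0=\sum_{E\in\M_\mu}\Bigl(\kappa_E\sum_b\bigl(w_{E,a,b}+\Lambda(2m+1-2j)\bigr)x_{I_k,b}
    +\Lambda j^2\kappa_E+\kappa_E^2\Bigr).
  \end{equation}
  The summands depend on disjoint sets of choices, so every minimizer minimizes each of them.

  Consider an edge $E\in\M_\mu$ with $j\le\nu(E,a)$.  The coefficient of $x_{I_k,b}$ in the inner sum is positive for
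  $b\notin S(E,a)$.  For $b\in S(E,a)$ it equals
  \begin{equation*}
    \Lambda(2\pi(b)-2j-1)-2(\theta_{\pi(b)}-\theta_{\pi(b)-1}).
  \end{equation*}
  As $\Lambda>2K^{k-1}$, this is negative if $\pi(b)\le j$ and positive otherwise.  The negative coefficients add up to
  $-\Lambda j^2-2\theta_j$.  So for given $\kappa_E\ge1$ the minimum of the summand is $\kappa_E^2-2\theta_j\kappa_E$.
  The number $\kappa_E$ ranges over $\mathcal{K}$, which contains $\theta_j$.  It follows that every minimizer satisfies
  \begin{equation}
    \label{eq:minimizer}
    \kappa_E=\theta_j\qquad\text{and}\qquad\{b:x_{I_k,b}=1\}=\pi^{-1}([j]).
  \end{equation}

  \emph{Step 5: Counting tables.}  With $B=m^2+1$ we use the statistic
  \begin{equation*}
    c=\sum_{I}\Bigl(B^{2I}\sum_b b\,x_{I,b}+B^{2I+1}\sum_Lz_{I,L}\Bigr).
  \end{equation*}
  It has the form \eqref{eq:statistic} with $N=O(n)$ and $\ell=n^{o(1)}$.  The inner sums are the digits of $c$ in base
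  $B$.  For a factor block we have $\sum_Lz_{I,L}=\kappa_I+1$.  So by \eqref{eq:minimizer}, the number $T_f(\mu,a,j)$
  determines $\theta_j$ and $\sum_{\pi(b)\le j}b$ for every row $(E,a)$ with $E\in\M_\mu$ and $j\le\nu(E,a)$.  The
  successive differences of the latter sums are the values $\pi^{-1}(j)$.  Every edge lies in some $\M_\mu$.  Hence $T_f$
  determines all the choices \eqref{eq:data}.

  Apply Proposition~\ref{prop:tables} to $\Delta_1$.  The resulting complex $\Delta'$ extends $\Delta_0$ by universal
  variables with $O(n/\omega^2+\sqrt n+\ell)$ states in total.  For large $n$ this is at most $n/\omega$, and so
  \begin{equation*}
    \phi(\Delta)\ge\phi(\Delta')\ge\prod_{(E,a)}\nu(E,a)!\;|\mathcal{K}|^{\nu(E,a)} .
  \end{equation*}
  We have $\nu!\ge m^\nu\mathrm{e}^{-m}$ for all $\nu\ge0$, and there are $O(n^k/m)$ rows.  With \eqref{eq:rows} we obtain
  \begin{equation*}
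    \log\phi(\Delta)\ge(1-o(1))\,D\,\log(m|\mathcal{K}|)-O(n^k)=\Bigl(\frac{k+1}{2}-o(1)\Bigr)D\log n .\qedhere
  \end{equation*}
\end{proof}

\section{Relations to cut polytopes and oriented matroids}
\label{sec:relations}

We now translate Theorem~\ref{thm:main} into three other settings.  The \emph{cut polytope} $\CUT(G)$ of a simple graph
$G$ with $d$ edges is the convex hull of the incidence vectors of its cuts.  It is a full-dimensional $0/1$-polytope in
$\mathbb{R}^d$ \cite{DL97}.

\begin{Cor}
  \label{cor:cut}
  Fix $\gamma>0$.  Let $G$ be a graph with $n\to\infty$ vertices and $d$ edges whose vertex connectivity is at least
  $\gamma n$.  Then the number of facets and the number of faces of $\CUT(G)$ are both $d^{(3/4+o(1))d}$.
\end{Cor}
\begin{proof}
  There are at most $2^n$ cuts, and $d\ge\gamma n^2/2$.  So the upper bound follows from Proposition~\ref{prop:upper}.

  For the lower bound we find $\lfloor n/\log^2n\rfloor$ disjoint connected sets of $O(\log n)$ vertices, each of which
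  contains a neighbor of every vertex of $G$.  We choose them one at a time, so that only $o(n)$ vertices are ever used.
  At each stage the unused vertices induce a connected graph, and every vertex of $G$ has at least $\gamma n/2$ unused
  neighbors.  Hence $O(\log n)$ random unused vertices contain a neighbor of every vertex with positive probability.  A
  connected graph with at most $n$ vertices and minimum degree at least $\gamma n/2$ has diameter $O(1/\gamma)$.  So
  $O(\log n)$ further unused vertices make the set connected.

  Contract each of these sets to one vertex, and remove loops and parallel edges.  The resulting graph $G'$ has
  $n-o(n)$ vertices and $d-o(n^2)$ edges, and each contracted vertex is adjacent to all other vertices.  The polytope
  $\CUT(G')$ is affinely isomorphic to the face of $\CUT(G)$ on which no contracted edge is cut.

  Let $u$ be a contracted vertex.  Describe a cut of $G'$ by the indicators $x_v$ that $v$ is separated from $u$.  The
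  coordinates of the cut are $x_v$ for the edges $uv$, and $x_v+x_w-2x_vx_w$ for the other edges $vw$.  Thus $\CUT(G')$
  is affinely isomorphic to the marginal polytope of the complex $G'-u$ with binary variables.  (This is the covariance
  map of \cite{DL97}.)  Theorem~\ref{thm:main} applies with $k=r=2$.
\end{proof}

The case $G=K_n$ is \eqref{eq:cut}.  The corollary also covers the complete bipartite graphs $K_{n,n}$ and almost all
graphs.  Density alone does not suffice: for two disjoint copies of $K_n$ the polytope is a product, the facet numbers of
the factors add, and the constant for the facets drops to $3/8$.

Next consider $k$ parties, each of which chooses one of $n$ measurements with $r$ outcomes.  The \emph{Bell polytope} is
the convex hull of the deterministic behaviors, and its facets are the tight Bell inequalities \cite{BCPSW14}.  It is
the marginal polytope of the complex that has one variable for each measurement, and whose interactions contain at most
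one variable of each party.

\begin{Cor}
  For fixed $k,r\ge2$ and $n\to\infty$ the Bell polytope has $D^{(\frac{k+1}{2k}+o(1))D}$ facets, where
  $D=(n(r-1)+1)^k-1$ is its dimension.
\end{Cor}
\begin{proof}
  The upper bound is again Proposition~\ref{prop:upper}.  For each $i\le n/\log n$ require the $i$th variables of all
  parties to be equal.  This defines a facial set.  The corresponding face is the marginal polytope of the complex in
  which these $k$ variables are merged into one.  A set of at most $k$ variables is an interaction of the new complex
  exactly if it contains at most one unmerged variable of each party, because its merged variables can be assigned to
  the remaining parties.  So the merged variables are universal.  The new model has dimension $(1-o(1))D$, and
  Theorem~\ref{thm:main} applies.
\end{proof}

For two parties and two outcomes this gives $n^{(3/2+o(1))n^2}$ tight Bell inequalities.

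Finally, let $A$ be a non-negative matrix with row span $\LL_\Delta$.  In the oriented matroid of $A$ the positive
covectors correspond to the faces of $P_\Delta$, and the positive cocircuits correspond to the facets.  The
\emph{monomial parametrization} sends a vector $\zeta\ge0$, with one entry for each row of $A$, to the probability
measure proportional to $x\mapsto\prod_i\zeta_i^{A_{i,x}}$, provided that this function is not identically zero.  By
\cite[Section~2.3]{RKA11}, its image is all of $\overline{\mathcal{E}_\Delta}$ if and only if the rows of $A$ include a
positive cocircuit vector for every positive cocircuit.  Hence the least possible number of parameters is
$\phi(\Delta)$, and we obtain the following.

\begin{Cor}
  Under the assumptions of Theorem~\ref{thm:main}, the smallest monomial parametrization of the $D$-dimensional set
  $\overline{\mathcal{E}_\Delta}$ has $D^{(\frac{k+1}{2k}+o(1))D}$ parameters.
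\end{Cor}

\begin{Rem}[Typical facets]
  Formula \eqref{eq:cut} shows that the best known families of inequalities \cite{DL97} describe a vanishing fraction of
  the facets of $\CUT(K_n)$.  There are at most $(2B+1)^d$ facets with an integer normal vector whose entries are bounded
  by $B$ in absolute value.  So for every $\varepsilon>0$ almost all facets need a coefficient larger than
  $n^{3/2-\varepsilon}$ in absolute value.

  The hypermetric and gap inequalities have normal vectors $(b_ib_j)_{i<j}$ with $b\in\mathbb{R}^n$.  The face that such
  a vector defines is determined by the signs of $\langle b,x\pm y\rangle$ for $x,y\in\{-1,1\}^n$.  An arrangement of
  $2^{O(n)}$ hyperplanes in $\mathbb{R}^n$ has $2^{O(n^2)}$ cells of all dimensions, so these inequalities define only
  $2^{O(d)}$ facets.  Symmetry does not shorten the list of facets much either.  Permutations and switchings form a group
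  of order at most $2^nn!$, so the number of orbits of facets is still $d^{(3/4+o(1))d}$.
\end{Rem}

\end{document}
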